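\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\Ind}{\operatorname{Ind}\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\FP}{\operatorname{FPdim}}
\newcommand{\chr}{\operatorname{char}}
\newcommand{\lead}{\operatorname{in}}
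\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fp}{\mathfrak{p}}

\begin{document}

\title{Hilbert and Noether theorems for braided commutative algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study finitely generated commutative algebras in an arbitrary finite braided tensor category, among them the braided commutative Yetter-Drinfeld algebras over a finite-dimensional Hopf algebra. By means of the rigidity of the category, such an algebra is shown to be noetherian in every characteristic. We then prove that all of these algebras are finite over finitely generated algebras of invariants precisely when the characteristic is positive or the category is semisimple. In particular, finite braided tensor categories in positive characteristic are geometrically reductive, as conjectured in the symmetric case by Coulembier, Etingof, and Ostrik. It follows that finite incompressible symmetric tensor categories in positive characteristic are subterminal.
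\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Invariant theory rests on two finiteness results. By Hilbert's basis theorem, a finitely generated commutative algebra is noetherian. By Noether's theorem, if a finite group acts on it, then it is a finite module over the invariants, and these form a finitely generated algebra. The usual proof of the latter takes place on the action groupoid: its function algebra is finite and free over the base, so every function has a characteristic polynomial, whose coefficients are invariant.

For a finite-dimensional Hopf algebra acting on a commutative ring, Noether's theorem may fail in characteristic zero \cite{Zhu}, whereas Skryabin \cite{Skr} proved that it holds in positive characteristic. The commutativity adapted to a Hopf algebra is, however, {\em braided} (or {\em quantum}) commutativity \cite{CohWes}. The underlying ring is then noncommutative and has no obvious determinants, and even the basis theorem becomes a problem. Cohen, Westreich, and Zhu \cite{CohWesZhu} obtained a Noether theorem for triangular semisimple Hopf algebras, with restrictions on the characteristic.

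The same questions arise for commutative algebras in tensor categories, where there need not be any underlying ring. Venkatesh \cite{Ven} proved both theorems for symmetric fusion categories in positive characteristic, by reduction to the Verlinde category $\mathrm{Ver}_p$. Beyond the semisimple case, the main difficulty is to lift invariants. Coulembier, Etingof, and Ostrik \cite{CouEtiOst} call a symmetric tensor category {\em geometrically reductive} if for every epimorphism $X \to \one$ some symmetric power $S^n(X) \to \one$, $n \geq 1$, splits. They use this property to obtain uniqueness of fibre functors, verify it for the categories $\mathrm{Ver}_{2^n}$, and conjecture that it holds for every finite symmetric tensor category in positive characteristic.

In this paper, we prove this conjecture along with both finiteness theorems, and we do so without assuming the braiding to be symmetric. Theorems \ref{hilbert} \& \ref{noether} read as follows (the terminology is fixed in \S\ref{commalg}):

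\begin{theorem*}
Let $\cC$ be a finite braided tensor category over an algebraically closed field~$k$.
\begin{enumerate}
\item Every finitely generated commutative algebra in $\Ind$ is noetherian.
\item The following are equivalent:
\begin{enumerate}
\item $\chr k > 0$, or $\cC$ is semisimple;
\item for every finitely generated commutative algebra $A$ in $\Ind$, the $k$-algebra $A^\inv$ is finitely generated and $A$ is finite over it;
\item $\cC$ is geometrically reductive.
\end{enumerate}
\end{enumerate}
\end{theorem*}

We know of no earlier result of either kind for general finite braided tensor categories. Two consequences are drawn in Corollaries \ref{yd} \& \ref{subterminal}:

\begin{theorem*}
\
\begin{enumerate}
\item A finitely generated braided commutative Yetter-Drinfeld algebra $R$ over a finite-dimensional Hopf algebra $H$ is a noetherian PI ring, and so is $R \# H$. In positive characteristic, both are finite over a finitely generated central subalgebra consisting of invariant and coinvariant elements of $R$.
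\item A finite incompressible symmetric tensor category in positive characteristic is subterminal.
\end{enumerate}
\end{theorem*}

In the Hopf case, our setting is that of Chemla, Gavarini, and Kowalzig \cite{CheGavKow}. For $R$ and $H$ as above, the action groupoid is replaced by the {\em action bialgebroid} $R \# H$ of \cite{BrzMil}, and \cite[Thm.~2.7]{CheGavKow} identifies its dual over $R$ with the action bialgebroid $H^* \# R$ of the dual. At the level of modules, this identification corresponds to the standard duality adjunction that we use, which makes sense in any finite tensor category. It turns the elements of $R$ into module maps from $R$ to the dual, and the dual is only $\dim H$ times as large as $R$. If $R$ is prime, braided commutativity converts this estimate into a representation of $R \# H$ by matrices of finite size over a {\em commutative} field. Characteristic polynomials then become available again.

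Several ideas are adapted from earlier work. Bounding a dimension over the invariants by a Goldie rank goes back to Bergen, Cohen, and Fischman \cite{BerCohFis}, the growth estimate is that of Stephenson and Zhang \cite{SteZha}, and the trace ring construction is classical in PI theory \cite{McCRob}. Arguing on a minimal counterexample follows Nagata \cite{Nag}.

The paper is arranged as follows. Section \ref{one} introduces the smash product attached to a commutative algebra, together with its dual. Section \ref{two} shows that a prime algebra shares a nonzero ideal with an algebra that is finite over its invariants. Section \ref{three} deduces the two finiteness theorems, and Section \ref{four} contains the applications. The standard facts we need on tensor categories and polynomial identities are collected in two appendices.

\subsection*{Notation}
Throughout, $k$ is an algebraically closed field and $\cC$ a finite braided tensor category over $k$ in the sense of \cite{EGNO}, with unit $\one$, braiding $\beta$, and ind-completion $\Ind$. We fix a projective generator $P \in \cC$ and write
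$$
F := \Hom(P,-), \qquad M^\inv := \Hom(\one, M).
$$
An ordinary $k$-algebra is called {\em affine} if it is finitely generated. Associativity and unit constraints are suppressed.

\section{Action algebras and their duals}
\label{one}

This section translates modules over an algebra in $\Ind$ into modules over an ordinary ring, and records the form of duality needed later on.

\subsection{Commutative algebras}
\label{commalg}
An {\em algebra} is an associative unital algebra $(A,m)$ in $\Ind$, and a {\em module} is a left module in $\Ind$. For subobjects $Y, Z \subseteq A$, we denote by $YZ$ the image of $Y \otimes Z$ under $m$. The algebra is {\em commutative} if $m \circ \beta_{A,A} = m$. In this case $YZ = ZY$, so every submodule of $A$ is a two-sided ideal. Moreover, $A^\inv \simeq \End_A(A)$ is a commutative $k$-algebra that acts on every module by module endomorphisms. We call $A \neq 0$ {\em prime} if products of nonzero ideals are nonzero, and {\em simple} if it has no nonzero proper ideal. It is {\em semiprime} if it has no nonzero nilpotent ideal.

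A {\em graded} algebra will always be of the form $A = \bigoplus_{n \geq 0} A_n$ with $A_0 = \one$ and $A_n \in \cC$. For $X \in \cC$, the basic example is the {\em symmetric algebra} $S(X) = \bigoplus_n S^n(X)$, the quotient of the tensor algebra by the ideal generated by the image of $\beta_{X,X} - \id$. As $S^n(X)$ is the object of coinvariants of the braid group on $X^{\otimes n}$, this algebra is commutative. Any morphism from $X$ to a commutative algebra extends to $S(X)$.

\begin{definition}
Let $A$ be a commutative algebra.
\begin{enumerate}
\item $A$ is {\em finitely generated} if it is a quotient of $S(X)$ for some $X \in \cC$. A module is {\em finitely generated} if it is a quotient of $A \otimes X$ for some $X \in \cC$.
\item $A$ is {\em noetherian} if every finitely generated module satisfies the ascending chain condition on submodules. Equivalently, $A \otimes P$ does.
\item A module $M$ is {\em finite over} a subalgebra $Z \subseteq A^\inv$ if $F(M)$ is a finitely generated $Z$-module. We call $A$ {\em module-finite} if it is finite over an affine subalgebra of $A^\inv$.
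\end{enumerate}
\end{definition}

\begin{rem}
\label{finiteness}
Let $M$ be finite over an affine $Z$. Then $\Hom(P',M)$ is a finitely generated $Z$-module for every projective $P' \in \cC$. Hence so are $M^\inv$ and $\Ext^1(\one, M)$, as one sees from a projective resolution of $\one$. By \eqref{adj}, also $M \otimes X$ is finite over $Z$ for $X \in \cC$, and so are its subquotients. In particular, if $A$ is finite over $Z$, then every finitely generated module is finite over $Z$, and $A^\inv$ is affine.
\end{rem}

\begin{lemma}
\label{rightlinear}
Let $I$ be an ideal of a commutative algebra $A$. Every module map $c \colon I \to A$ is also right linear, that is, $c \circ m = m \circ (c \otimes \id)$ on $I \otimes A$.
\end{lemma}

\begin{proof}
By commutativity, left linearity, and naturality of the braiding,
$$
c \circ m = c \circ m \circ \beta_{I,A} = m \circ (\id \otimes c) \circ \beta_{I,A} = m \circ \beta_{A,A} \circ (c \otimes \id) = m \circ (c \otimes \id). \qedhere
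$$
\end{proof}

\subsection{The action algebra}
For a commutative algebra $A$, we define its {\em action algebra} $\Gamma$ and the $\Gamma$-module $V$ by
$$
\Gamma := \End_A(A \otimes P)^\op, \qquad V := F(A).
$$
Here we identify $F(M) = \Hom_A(A \otimes P, M)$ for any module $M$, and $\Gamma$ acts by precomposition.

\begin{lemma}
\label{action}
\
\begin{enumerate}
\item $F$ is an equivalence between $A$-modules and left $\Gamma$-modules. In particular, the ideals of $A$ correspond to the submodules of $V$, and $V$ is cyclic.
\item If $A$ is finitely generated, then $\Gamma$ is affine.
\item For an ideal $J \neq 0$, the subspace $\Gamma_J := \Hom_A(A \otimes P, J \otimes P)$ is a two-sided ideal of $\Gamma$, and $0 \neq \Gamma_J V \subseteq F(J)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The module $A \otimes P$ is a compact projective generator, and an epimorphism $P \to \one$ induces an epimorphism $v_0 \colon A \otimes P \to A$.

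(2) Since $F$ is exact, it suffices to consider $A = S(X)$. Then $\Gamma$ is graded, with finite-dimensional components $\Gamma_n = \Hom(P, A_n \otimes P)$. The submodule $A_{\geq 1} \otimes P$ is generated by $A_1 \otimes P$, so $\Gamma_{\geq 1} = \Gamma\, \Gamma_1$ by (1). Thus $\Gamma_0$ and $\Gamma_1$ generate $\Gamma$.

(3) As $JA = J$, we have $J \otimes P = J (A \otimes P)$. This submodule is therefore preserved by every endomorphism of $A \otimes P$, and is mapped into $J$ by every $v \in V$. Finally, $v_0$ maps it onto $J$, so $v_0 \circ \gamma \neq 0$ for some $\gamma \in \Gamma_J$.
\end{proof}

\subsection{The dual}
The adjunction \eqref{adj} only involves the right-hand tensor factor, hence respects left module structures. For every module $M$, it gives an isomorphism
\begin{equation}
\label{duality}
\Hom_A(M \otimes P, A) \simeq \Hom_A(M, A \otimes P^*), \qquad v \mapsto v^\flat,
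\end{equation}
natural in $M$. In other words, the dual of $A \otimes P$ over $A$ is $A \otimes P^*$. For $M = A$, every $v \in V$ becomes a module map $v^\flat \colon A \to A \otimes P^*$.

\begin{example}
\label{hopf}
Let $\cC$ consist of the finite-dimensional modules over a finite-dimensional quasitriangular Hopf algebra $H$, and take $P = H$. A commutative algebra $R$ in $\Ind$ is then a quantum commutative module algebra, and the $R$-matrix makes it a braided commutative Yetter-Drinfeld algebra. Here $\Gamma = R \# H$ is the action bialgebroid and $V = R$ is its base. The module $R \otimes H^*$ in \eqref{duality} is the dual $\Hom_R(R \# H, R)$ described in \cite[Thm.~2.7]{CheGavKow}. In terms of dual bases $\{e_j\}$ of $H$ and $\{e^j\}$ of $H^*$,
$$
v^\flat(r) = \textstyle\sum_j r\,(e_j v) \otimes e^j,
$$
so $v^\flat(1)$ is the $H^*$-coaction on $v$ used there to transport the base to the dual side.
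\end{example}

\section{Prime commutative algebras}
\label{two}

In this section, we construct the generic fibre of a prime algebra and show that it is finite-dimensional over a field. This has to be done before the basis theorem is available, so we begin with two auxiliary results.

\subsection{Algebras that are finite over a field}
The next lemma is close to \cite[Lem.~4.2]{SkrVOy} for Hopf algebras and to the radical theory of \cite{CouStrZor}. Since we need it over a field that is not algebraically closed, we give a direct proof.

\begin{lemma}
\label{artinian}
A prime commutative algebra $B$ that is finite over a field $K$, with $k \subseteq K \subseteq B^\inv$, is simple.
\end{lemma}

\begin{proof}
We use the notation $P_i$ and $d_i$ of Appendix \ref{A}. Finitely generated $B$-modules have finite length. On their real Grothendieck group, define a functional $d$ and an operator $\Theta$ by
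$$
d[M] := \textstyle\sum_i d_i \dim_K \Hom(P_i, M), \qquad \Theta[M] := \sum_i d_i\, [M \otimes P_i].
$$
The functional $d$ is positive on nonzero modules. By \eqref{adj} and \eqref{regular}, we have $d[M \otimes X] = \FP(X)\, d[M]$. Setting $\rho := \sum_i d_i \FP(P_i)$ and using \eqref{regular} once more, we get
\begin{equation}
\label{theta}
d \circ \Theta = \rho\, d, \qquad \Theta^2 = \rho\, \Theta.
\end{equation}

Let $J \neq 0$ be an ideal, and call a simple module {\em small} if $J$ annihilates it. If $L$ is small, then so are all composition factors of $L \otimes X$. Let $\delta$ be the functional that agrees with $d$ on the small simple modules and vanishes on the other ones.

Let now $L$ be simple and not small. Write $\Theta[L] = x + y$, where $x$ is a nonnegative combination of small simple modules and $y$ one of the others. By \eqref{theta},
$$
\delta(\Theta x) = d(\Theta x) = \rho\, d(x) = \rho\, \delta(\Theta[L]) = \delta(\Theta^2[L]) = \delta(\Theta x) + \delta(\Theta y),
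$$
so $\delta(\Theta y) = 0$. But $L$ is a quotient of $L \otimes P_0$, hence occurs in $y$ with positive coefficient. Therefore $\delta(\Theta[L]) = 0$. This means that no $L \otimes P_i$, and hence no $L \otimes X$ with $X \in \cC$, has a small composition factor.

Take for $L$ a minimal ideal of $B$. It is not small, since $JL \neq 0$. A nonzero module map $B \otimes P \to L$ is surjective and corresponds to a module map $B \to L \otimes P^*$. The kernel $N$ of the latter satisfies $NL = 0$, so $N = 0$. Thus $B$ has no small composition factor, while $B/J$ has only small ones. Hence $J = B$.
\end{proof}

\subsection{Growth}
The following argument is that of \cite{SteZha}. The existence of the generator $P$ allows it to be run with ideals only.

\begin{lemma}
\label{growth}
Let $A$ be a graded commutative algebra satisfying the ascending chain condition on graded ideals, and put $a_n := \FP(A_n)$. Then $\limsup_n a_n^{1/n} \leq 1$.
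\end{lemma}

\begin{proof}
Otherwise, $a_n/\alpha^n$ is unbounded for some $\alpha > 1$. Then there are infinitely many $n$ such that
$$
a_n > 0, \qquad a_{n-l} \leq \alpha^{-l} a_n \quad \text{for } 0 \leq l \leq n.
$$
Among these, choose $n_1 < n_2 < \cdots$ with $\FP(P) \sum_i \alpha^{-n_i} < 1$. Suppose that morphisms $f_i \colon P \to A_{n_i}$ have been chosen for $i < j$, and let $I$ be the ideal generated by their images. By commutativity, $I$ is the sum of the images of the associated maps $A \otimes P \to A$, whence
$$
\FP(I_{n_j}) \leq \FP(P) \textstyle\sum_{i<j} a_{n_j - n_i} < a_{n_j}.
$$
So there is $f_j \colon P \to A_{n_j}$ that does not factor through $I$. This produces an infinite strictly ascending chain of graded ideals, a contradiction.
\end{proof}

\subsection{The generic fibre}
Let $A$ be a prime commutative algebra. Its nonzero ideals are directed by reverse inclusion, as $0 \neq IJ \subseteq I \cap J$. We can therefore form the spaces of germs
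$$
K := \varinjlim_{I \neq 0} \Hom_A(I, A), \qquad W := \varinjlim_{I \neq 0} \Hom_A(I \otimes P, A).
$$

\begin{lemma}
\label{germs}
\
\begin{enumerate}
\item The transition maps of both systems are injective. In particular, $V \subseteq W$.
\item Composition makes $K$ a commutative field, and $W$ a module over $\Gamma \otimes_k K$.
\item Every nonzero $\Gamma$-submodule of $W$ meets $V$ nontrivially.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $w \colon I \otimes X \to A$ be a module map that vanishes on $J \otimes X$, where $0 \neq J \subseteq I$. Then
$$
J\, w(I \otimes X) = w(JI \otimes X) \subseteq w(J \otimes X) = 0,
$$
and primeness gives $w = 0$.

(2) A module map $w \colon I \otimes X \to A$ sends $JI \otimes X$ into $J$, so it can be composed with any $c \colon J \to A$ after restriction. This defines the product of $K$ and its action on $W$. A nonzero $c \colon I \to A$ is injective by (1), and its inverse is defined on the nonzero ideal $c(I)$. Given also $c' \colon J \to A$, Lemma \ref{rightlinear} yields
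$$
c' \circ c \circ m = m \circ (c \otimes c') = c \circ c' \circ m \qquad \text{on } I \otimes J,
$$
so $c$ and $c'$ commute on $IJ$. Thus $K$ is a field. The ring $\Gamma$ preserves each $I \otimes P$, hence acts on $W$ by precomposition, and this action commutes with that of $K$.

(3) Let $w \colon I \otimes P \to A$ be nonzero. As $A \otimes P$ is a generator, $w \circ \gamma \neq 0$ for some $\gamma \in \Gamma_I$. The germ $\gamma w$ is represented by $w \circ \gamma \in V$.
\end{proof}

The next step is where duality enters.

\begin{proposition}
\label{rank}
Let $A$ be a prime commutative algebra. Assume that $A$ is noetherian, or that it is graded and satisfies the ascending chain condition on graded ideals. Then the subspace $KV \subseteq W$ is finite-dimensional over $K$.
\end{proposition}

\begin{proof}
We claim that if $v_1, \ldots, v_r \in V$ are linearly independent over $K$, then
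\begin{equation}
\label{embedding}
(v_1^\flat, \ldots, v_r^\flat) \colon A^{\oplus r} \to A \otimes P^*
\end{equation}
is injective. By induction, we may assume that it is so on the first $r-1$ summands. A nonzero kernel would then project isomorphically onto a nonzero ideal $I$ in the last summand. This gives module maps $c_i \colon I \to A$ with $v_r^\flat|_I = \sum_{i<r} v_i^\flat \circ c_i$. By naturality of \eqref{duality},
$$
v_r|_{I \otimes P} = \textstyle\sum_{i<r} v_i \circ (c_i \otimes \id_P).
$$
Now $v_i = m \circ (\id \otimes \bar v_i)$ for some $\bar v_i \colon P \to A$, so Lemma \ref{rightlinear} gives $v_i \circ (c_i \otimes \id_P) = c_i \circ v_i$ on $I \otimes P$. Hence $v_r = \sum_{i<r} c_i v_i$ in $W$, which is excluded. This proves the claim.

If $A$ is noetherian, then $A \otimes P^*$ contains no infinite direct sum of nonzero submodules. By the claim, $V$ contains no infinite $K$-independent sequence.

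In the graded case, $V$ is spanned by homogeneous elements. Let $v_1, \ldots, v_r$ be homogeneous and $K$-independent, of degree at most $e$ with $e \geq 1$. Put $s_n := \FP(A_{\leq n})$. The map \eqref{embedding} sends $A_{\leq n}^{\oplus r}$ into $A_{\leq n+e} \otimes P^*$, so
$$
r\, s_n \leq \FP(P)\, s_{n+e} \qquad \text{for all } n.
$$
If $r > \FP(P)$, then $s_n$ grows exponentially, contradicting Lemma \ref{growth}. Hence $\dim_K KV \leq \FP(P)$.
\end{proof}

\begin{theorem}
\label{generic}
Let $A$ be a finitely generated algebra as in Proposition \ref{rank}. Then:
\begin{enumerate}
\item $A$ embeds into a simple commutative algebra $Q$ with $Q^\inv = K$, and $Q$ is finite over $K$.
\item There is an affine subalgebra $T \subseteq K$ such that the subalgebra $A' := TA \subseteq Q$ is finite over $T$, and every nonzero ideal $J$ of $A$ contains $tA'$ for some $t \in K^\times$. In particular, $t \in J^\inv$.
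\end{enumerate}
\end{theorem}

\begin{proof}
(1) Consider the commutative algebra $A \otimes_k K$. Its modules are the $A$-modules with a commuting action of $K$, so $F$ identifies them with the modules over $\Gamma \otimes_k K$. The kernel of $V \otimes_k K \to KV$ corresponds to a submodule of $A \otimes_k K$, that is, to an ideal. Let $Q$ be the quotient algebra, so that $F(Q) = KV$. It contains $A$, and it is finite over $K \subseteq Q^\inv$ by Proposition \ref{rank}.

By Lemma \ref{germs}\,(3), every nonzero ideal of $Q$ meets $A$. Hence $Q$ is prime, and thus simple by Lemma \ref{artinian}. Equivalently, $KV$ is a simple module over $\Gamma \otimes_k K$.

Let $\varphi \neq 0$ be an endomorphism of this module. By Lemma \ref{germs}\,(3), the $\Gamma$-module $V \cap \varphi^{-1}(V)$ is nonzero, so it equals $F(I)$ for an ideal $I \neq 0$. The restriction of $\varphi$ to it is $F(c)$ for a module map $c \colon I \to A$. Then $\varphi - c$ has a nonzero kernel and therefore vanishes. We conclude that
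$$
Q^\inv = \End_{\Gamma \otimes_k K}(KV) = K.
$$

(2) Let $\Lambda$ be the image of $\Gamma$ in $\End_K(KV) \simeq M_r(K)$. It is affine by Lemma \ref{action}\,(2), and $K\Lambda = M_r(K)$ by the density theorem. Let $T$ be as in Lemma \ref{trace}. Since $V$ is cyclic, $F(A') = TV$ is a cyclic $T\Lambda$-module, hence finitely generated over $T$.

For an ideal $J \neq 0$, the image $\fa$ of $\Gamma_J$ is a nonzero ideal of $\Lambda$ with $\fa V \subseteq F(J)$, by Lemma \ref{action}\,(3). Choose $t \in K^\times$ with $tT \subseteq \fa$. Then $F(tA') = tTV \subseteq F(J)$, that is, $tA' \subseteq J$.
\end{proof}

\begin{corollary}
\label{someinvariant}
Let $A \neq \one$ be a finitely generated prime graded commutative algebra with the ascending chain condition on graded ideals. Then $A$ has a nonzero homogeneous invariant of positive degree.
\end{corollary}

\begin{proof}
Take a nonzero homogeneous component of the element $t$ that Theorem \ref{generic} provides for $J = A_{\geq 1}$.
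\end{proof}

\section{The finiteness theorems}
\label{three}

Both theorems will be proved by passing to a minimal counterexample, to which the results of the previous section apply.

\subsection{The basis theorem}
Let $A$ be a graded commutative algebra, $M$ a nonnegatively graded module, and $L \subseteq M$ any submodule. The images of $L \cap M_{\leq n}$ in $M_n$ form a graded submodule $\lead(L)$ of leading terms. If $L \subsetneq L'$, then $\lead(L) \subsetneq \lead(L')$, and for ideals one has $\lead(I) \lead(J) \subseteq \lead(IJ)$. Hence both the ascending chain condition on $M$ and primeness of $A$ can be tested on graded submodules.

\begin{lemma}
\label{presented}
Let $A$ be a graded commutative algebra generated by $A_1$, and $I$ a graded ideal such that $A/I$ is noetherian. Then $I$ is finitely generated.
\end{lemma}

\begin{proof}
We may assume $I \subseteq A_{\geq 1}$. Let $N$ be the preimage of $I$ under the epimorphism $m \colon A \otimes A_1 \to A_{\geq 1}$. It contains $I \otimes A_1$, and $N/(I \otimes A_1)$ is a graded submodule of $(A/I) \otimes A_1$, hence finitely generated. Applying $m$, we find a finitely generated graded ideal $I'$ with
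$$
I = I' + I A_1 = I' + A_1 I.
$$
Induction on the degree gives $I = I'$.
\end{proof}

\begin{theorem}
\label{hilbert}
Every finitely generated commutative algebra in $\Ind$ is noetherian.
\end{theorem}

\begin{proof}
It suffices to treat $S = S(X)$. Suppose that $S$ is not noetherian, and consider the graded ideals $I$ for which $S/I$ is not noetherian. The union of a chain of such ideals is again one of them: otherwise it would be finitely generated by Lemma \ref{presented}, hence a member of the chain. By Zorn's lemma, we obtain a graded quotient $A$ of $S$ that is not noetherian, whereas $A/J$ is noetherian for every graded ideal $J \neq 0$. By Lemma \ref{presented} again, all graded ideals of $A$ are finitely generated. Put $M := A \otimes P$.

The algebra $A$ is prime. Indeed, let $JJ' = 0$ for nonzero graded ideals $J, J'$. Then $J'M = J' \otimes P$ is a finitely generated module over $A/J$, and $M/J'M$ is one over $A/J'$. So $M$ would satisfy the ascending chain condition.

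Since $A \neq \one$, Corollary \ref{someinvariant} provides a homogeneous $0 \neq t \in A^\inv$ of positive degree, and $A/tA$ is noetherian. We finish as in \cite[Lem.~8.2]{ArtTatVdB}. Choose a graded submodule $L \subseteq M$ that is maximal among those that are not finitely generated, and let $L' \supseteq L$ be its preimage under $t$. As $L/(L \cap tM)$ embeds into $M/tM$, we have
$$
L = L'' + tL'
$$
for a finitely generated graded submodule $L''$. If $L' \neq L$, then $L'$ is finitely generated, and hence so is $L$. If $L' = L$, then $L = L''$ by induction on the degree. Both cases are contradictory.
\end{proof}

\begin{corollary}
\label{nullstellensatz}
A finitely generated simple commutative algebra $A$ in $\Ind$ belongs to $\cC$, and $A^\inv = k$.
\end{corollary}

\begin{proof}
By Theorem \ref{hilbert}, we may apply Theorem \ref{generic} with $J = A$. Since $A$ is simple, $A^\inv$ is a field, so $t$ is invertible in $A^\inv$ and $A' = A$. Hence $A$ is module-finite. The affine field $A^\inv$ equals $k$, and so $F(A)$ is finite-dimensional.
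\end{proof}

\begin{corollary}
\label{conductor}
Let $A \neq 0$ be a finitely generated semiprime commutative algebra. Then there are a module-finite commutative algebra $A' \supseteq A$ and an element $t \in A^\inv$ that acts injectively on $A'$ and satisfies $tA' \subseteq A$.
\end{corollary}

\begin{proof}
By Theorem \ref{hilbert} and the usual noetherian induction, some finite product of prime ideals is zero. As $A$ is semiprime, we can write $0 = \fp_1 \cap \dots \cap \fp_s$ as an irredundant intersection of primes. The ideal $J_i := \bigcap_{j \neq i} \fp_j$, understood to be $A$ if $s = 1$, maps isomorphically onto a nonzero ideal of $A/\fp_i$. Theorem \ref{generic} gives a module-finite algebra $A_i' \supseteq A/\fp_i$ and an invariant $t_i$ that acts injectively on it, with $t_i A_i' \subseteq J_i$. Set $A' := \prod_i A_i'$ and $t := (t_1, \ldots, t_s)$. Then $tA' \subseteq \bigoplus_i J_i \subseteq A$.
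\end{proof}

\subsection{Lifting invariants}
The characteristic of $k$ has played no role so far. It enters through the following lemma.

\begin{lemma}
\label{lifting}
Assume that $\chr k = p > 0$ or that $\cC$ is semisimple. Let $B$ be a commutative algebra and $N$ an ideal. In each of the following two cases, every $y \in (B/N)^\inv$ has a positive power that lifts to $B^\inv$:
\begin{enumerate}
\item $N$ is nilpotent;
\item $B$ is module-finite and $N = tB$, where $t \in B^\inv$ acts injectively on $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\cC$ is semisimple, then $\one$ is projective and $y$ itself lifts. So let $\chr k = p$.

(1) By iteration, we may assume $N^2 = 0$. Let $\partial \colon (B/N)^\inv \to \Ext^1(\one, N)$ be the connecting map. Thus $\partial y$ is the class of the extension
$$
0 \to N \to E_y \to \one \to 0
$$
obtained by pulling back $B \to B/N$ along $y$. For two invariants $y, z$, the projections to $\one$ identify $(E_y \otimes E_z)/(N \otimes N)$ with $E_y \times_\one E_z$. This is the extension of $\one$ by $N \oplus N$ with class $(\partial y, \partial z)$. The multiplication of $B$ maps it to $E_{yz}$, inducing right multiplication by $z$ on the first copy of $N$ and left multiplication by $y$ on the second. Since the braiding with $\one$ is trivial, invariants of $B/N$ act on $N$ in the same way from both sides. Therefore
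$$
\partial(yz) = z\, \partial y + y\, \partial z,
$$
and $\partial(y^p) = p\, y^{p-1} \partial y = 0$. Hence $y^p$ lifts.

(2) By Remark \ref{finiteness}, $\Ext^1(\one, B)$ is a finitely generated module over the affine algebra $B^\inv$. Its $t$-power torsion is thus annihilated by some $t^e$. By (1), a power $y^n$ lifts to $y' \in (B/t^{e+1}B)^\inv$. Consider the morphism of short exact sequences
$$
\begin{array}{ccccccccc}
0 & \to & B & \xrightarrow{\ t^{e+1}\ } & B & \to & B/t^{e+1}B & \to & 0 \\[1mm]
 & & \big\downarrow {\scriptstyle t^e} & & \big\| & & \big\downarrow & & \\[1mm]
0 & \to & B & \xrightarrow{\ \ \ t\ \ \ } & B & \to & B/tB & \to & 0.
\end{array}
$$
The obstruction $\xi \in \Ext^1(\one, B)$ to lifting $y'$ satisfies $t^{e+1} \xi = 0$, hence $t^e \xi = 0$. But $t^e \xi$ is the obstruction to lifting $y^n$.
\end{proof}

\subsection{Noether's theorem and geometric reductivity}
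As in the symmetric case, we call $\cC$ {\em geometrically reductive} if, for every epimorphism $X \to \one$ in $\cC$, the induced epimorphism $S^n(X) \to \one$ splits for some $n \geq 1$.

\begin{theorem}
\label{noether}
For a finite braided tensor category $\cC$, the following are equivalent:
\begin{enumerate}
\item $\chr k > 0$, or $\cC$ is semisimple;
\item for every finitely generated commutative algebra $A$ in $\Ind$, the algebra $A^\inv$ is affine and $A$ is finite over it;
\item $\cC$ is geometrically reductive.
\end{enumerate}
\end{theorem}

\begin{proof}
$(1) \Rightarrow (2)$. By Remark \ref{finiteness}, we have to show that $A$ is module-finite. By Theorem \ref{hilbert} and noetherian induction, we may assume that $A \neq 0$ and that $A/J$ is module-finite for every ideal $J \neq 0$.

Suppose first that $A$ has an ideal $N \neq 0$ with $N^2 = 0$. Then $A/N$ is finite over some $k[y_1, \ldots, y_s] \subseteq (A/N)^\inv$. By Lemma \ref{lifting}\,(1), powers of the $y_i$ lift to elements $z_i \in A^\inv$, and $A/N$ is finite over $Z := k[z_1, \ldots, z_s]$. By Theorem \ref{hilbert}, $N$ is a finitely generated $A/N$-module, hence finite over $Z$ as well. So $A$ is finite over $Z$.

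Suppose now that $A$ is semiprime. Take $A'$ and $t$ as in Corollary \ref{conductor}, and put $\fc := tA'$. This is a nonzero ideal of both $A$ and $A'$. So $A/\fc$ is finite over some
$$
k[y_1, \ldots, y_s] \subseteq (A/\fc)^\inv \subseteq (A'/tA')^\inv.
$$
By Lemma \ref{lifting}\,(2), powers of the $y_i$ lift to elements $z_i$ of $Z' := (A')^\inv$. Modulo $\fc$, the morphism $z_i \colon \one \to A'$ factors through $A/\fc$, and therefore $z_i \in A^\inv$. Thus $A/\fc$ is finite over $Z := k[z_1, \ldots, z_s] \subseteq A^\inv$.

The $A$-module $A' \simeq \fc$ is finitely generated by Theorem \ref{hilbert}. Hence $A'/\fc$ is a finitely generated $A/\fc$-module, and so it is finite over $Z$. As $t$ acts injectively, $\fc^\inv = tZ'$. It follows that $Z'/tZ' \subseteq (A'/\fc)^\inv$ is a finitely generated $Z$-module. Since $tZ' \subseteq A^\inv$, the affine algebra $Z'$ is a finitely generated $A^\inv$-module. By the Artin--Tate lemma, $A^\inv$ is affine. Finally, $A'$ is finite over $Z'$, hence over $A^\inv$, and so is its submodule $A$.

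$(2) \Rightarrow (3)$. An epimorphism $X \to \one$ induces a graded epimorphism $S(X) \to S(\one) = k[u]$. By (2), $k[u]$ is finite over the image of $S(X)^\inv$. This image is a graded subalgebra, so it contains $u^n$ for some $n \geq 1$. A preimage of $u^n$ of degree $n$ is the required splitting.

$(3) \Rightarrow (1)$. Let $\chr k = 0$ and let $\cC$ not be semisimple. Then $\one$ is not projective, so there is an extension
$$
0 \to Y \to X \xrightarrow{\ \varepsilon\ } \one \to 0
$$
in $\cC$ with class $\xi \neq 0$. Let $X^{(n)} \subseteq X^{\oplus n}$ be the $n$-fold fibre product over $\one$, and let $E_n$ be its quotient by the kernel of the sum $Y^{\oplus n} \to Y$. This is an extension of $\one$ by $Y$ with class $n\xi \neq 0$, and $X^{(n)} \to E_n$ is invariant under permutations of the factors.

Applying $\varepsilon$ to all tensor factors but one defines a morphism $X^{\otimes n} \to X^{(n)}$ over $\one$. By naturality of $\beta$, it intertwines the generators of the braid group with the adjacent transpositions. Hence $S^n(X) \to \one$ factors through $E_n \to \one$, and cannot split for any $n \geq 1$.
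\end{proof}

\begin{rem}
Under the conditions of Theorem \ref{noether}, invariants lift up to powers along {\em every} epimorphism $A \to B$ of commutative algebras. Indeed, for $y \in B^\inv$, choose a subobject $X \in \cC$ of $A \times_B \one$ that maps onto $\one$. The composite of a splitting $\one \to S^n(X)$ with $S^n(X) \to A$ lifts $y^n$. Our arguments give no bound on $n$, nor on the degrees of generating invariants.
\end{rem}

\section{Applications}
\label{four}

We now return to the two settings from the introduction, Hopf algebras and symmetric tensor categories.

\subsection{Action bialgebroids}
Let $H$ be a finite-dimensional Hopf algebra over $k$, with Drinfeld double $D$. Left-right Yetter-Drinfeld modules over $H$ are the same as $D$-modules. The braided commutative Yetter-Drinfeld algebras are precisely the commutative algebras in $\Ind$, for $\cC$ the category of finite-dimensional $D$-modules.

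\begin{corollary}
\label{yd}
Let $R$ be a braided commutative Yetter-Drinfeld algebra over $H$ that is affine as a $k$-algebra.
\begin{enumerate}
\item $R$ and the action bialgebroid $R \# H$ are left and right noetherian PI rings.
\item If $\chr k > 0$, or if $D$ is semisimple, then $Z := R^H \cap R^{\mathrm{co}\, H}$ is an affine central subalgebra of $R \# H$, and $R$ and $R \# H$ are finitely generated $Z$-modules. In particular, $R^H$ and $R^{\mathrm{co}\, H}$ are affine.
\end{enumerate}
\end{corollary}

\begin{proof}
The algebra $R$ is generated by a finite-dimensional $D$-submodule, so it is finitely generated in $\Ind$. Take $P = D$, so that $F$ is the forgetful functor and $\Gamma = R \# D$.

(1) By Theorem \ref{hilbert}, $R \# D$ is left noetherian. It is free as a right $R$-module, so $R$ is left noetherian. The same argument applies to $R^\op$ in the category with reversed tensor product, so $R$ is right noetherian.

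Next, some finite product of primes $\fp_i$ of the algebra $R \in \Ind$ vanishes. By Theorem \ref{generic}, each $R/\fp_i$ embeds into an algebra that is finite-dimensional over a central subfield. Hence $R$ satisfies a polynomial identity. Both properties pass to $R \# H$, which is free of finite rank over $R$ on either side and embeds into a matrix ring over $R$.

(2) We have $Z = R^D = R^\inv$, which commutes with both $R$ and $H$. Now apply Theorem \ref{noether}. The subalgebras $R^H$ and $R^{\mathrm{co}\, H}$ are $Z$-submodules of $R$, hence finitely generated over $Z$.
\end{proof}

\subsection{Incompressible categories}
Recall from \cite{CouEtiOst} that a symmetric tensor category is {\em incompressible} if every symmetric tensor functor out of it is an embedding, in particular fully faithful. It is {\em subterminal} if any symmetric tensor category admits at most one symmetric tensor functor to it, up to isomorphism. Finally, it is {\em maximally nilpotent} if
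\begin{itemize}
\item[--] $S(L)$ has finite length for every simple object $L \not\simeq \one$, and
\item[--] for every non-split monomorphism $u \colon \one \to X$, one has $u^n = 0$ in $S^n(X)$ for some~$n$.
\end{itemize}
We shall use two known results. First, a finite symmetric tensor category that is maximally nilpotent and geometrically reductive is subterminal \cite{CouEtiOst}. Second, a simple algebra $B$ in a finite tensor category $\cC$ is exact \cite{CouStrZor}; if $\cC$ is symmetric and $B$ is commutative, it follows that the $B$-modules in $\cC$ form a finite symmetric tensor category, see \cite{CouStrZor, ShiYas}.

The next statement is the finite case of the conjecture in \cite{CouEtiOst} that incompressible categories are subterminal. Its first step, on simple algebras, follows \cite{CouStrZor}.

\begin{corollary}
\label{subterminal}
Let $\chr k > 0$. Every finite incompressible symmetric tensor category $\cC$ is maximally nilpotent, geometrically reductive, and subterminal.
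\end{corollary}

\begin{proof}
By Theorem \ref{noether} and the first result just quoted, it suffices to prove that $\cC$ is maximally nilpotent.

Let $B$ be a finitely generated simple commutative algebra. It belongs to $\cC$ by Corollary \ref{nullstellensatz}. The functor $X \mapsto B \otimes X$ into the $B$-modules is then a symmetric tensor functor, hence fully faithful. So $\Hom(X, \one) \simeq \Hom(X, B)$ for all $X \in \cC$, that is, $B = \one$. Consequently, every nonzero finitely generated commutative algebra admits an algebra morphism to $\one$.

Let $u \colon \one \to X$ be non-split. Then $S(X)/(u-1)$ has no algebra morphism to $\one$, so it vanishes. As it is the direct limit of the $S^n(X)$ along multiplication by $u$, we obtain $u^n = 0$ for some $n$.

Let $L \not\simeq \one$ be simple, and suppose that $S = S(L)$ has infinite length. Choose a graded ideal $\fp$ that is maximal among those containing no power of $S_{\geq 1}$. Then $A := S/\fp$ is prime and different from $\one$. By Corollary \ref{someinvariant}, it has a homogeneous invariant $t \neq 0$ of positive degree. The element $t - 1$ acts injectively on $A$ and is not invertible in the graded domain $A^\inv$, so $A/(t-1) \neq 0$. Thus there is an algebra morphism $A \to \one$ sending $t$ to $1$. But any such morphism vanishes on the image of $L$, hence on $A_{\geq 1}$, a contradiction.
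\end{proof}

\begin{example}
The Verlinde categories $\mathrm{Ver}_{p^n}$ are finite and incompressible \cite{BenEtiOst}. So Corollary \ref{subterminal} applies to them for every prime $p$, and all finitely generated commutative algebras in their ind-completions are noetherian and module-finite.
\end{example}

\appendix

\section{Finite tensor categories}
\label{A}

The facts in this appendix can be found in \cite[\S\S2.10, 4.2, 4.5, 6.1]{EGNO}, or follow directly by passing to direct limits.

\subsection{}
The category $\Ind$ is a Grothendieck category in which the objects of $\cC$ are compact and the projectives of $\cC$ remain projective. The functor $F$ is exact and faithful, and it commutes with direct limits. The tensor product is exact and commutes with direct limits in each variable. For $X \in \cC$ and $M, N \in \Ind$, there are natural isomorphisms
\begin{equation}
\label{adj}
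\Hom(M \otimes X, N) \simeq \Hom(M, N \otimes X^*), \qquad \Hom(M, N \otimes X) \simeq \Hom(M \otimes {}^*\!X, N).
\end{equation}
The tensor product of a projective object of $\cC$ with any object of $\cC$ is projective. In particular, $\cC$ is semisimple if and only if $\one$ is projective.

\subsection{}
The Frobenius-Perron dimension $\FP$ is additive on short exact sequences, multiplicative on tensor products, invariant under duals, and at least $1$ on nonzero objects. Let $X_0 = \one, X_1, \ldots$ be the finitely many simple objects, $P_i$ their projective covers, and $d_i := \FP(X_i)$. In the real split Grothendieck group of projective objects, one has
\begin{equation}
\label{regular}
\textstyle\sum_i d_i\, [P_i \otimes X] = \FP(X) \sum_i d_i\, [P_i] \qquad \text{for all } X \in \cC.
\end{equation}

\section{Trace rings}
\label{B}

We use two classical theorems of PI theory, see \cite[Ch.~13]{McCRob}.
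\begin{itemize}
\item[--] (Razmyslov) For every $r \geq 1$, there is a multilinear noncommutative polynomial $g(x_1, \ldots, x_{r^2}, y_1, \ldots, y_l)$ with integer coefficients, alternating in the $x_i$, whose values on $M_r(K)$ are scalar and not all zero, for any field $K$.
\item[--] (Shirshov) Let an algebra over a commutative ring $T$ be generated by finitely many elements and satisfy the standard identity of degree $d$. If all words of length at most $d$ in the generators are integral over $T$, then the algebra is a finitely generated $T$-module.
\end{itemize}
The following consequence is standard as well. We include its proof to have it in the exact form used above.

\begin{lemma}
\label{trace}
Let $K \supseteq k$ be a field and $\Lambda \subseteq M_r(K)$ an affine $k$-subalgebra with $K\Lambda = M_r(K)$. Then there is an affine $k$-subalgebra $T \subseteq K$ such that $T\Lambda$ is a finitely generated $T$-module, and every nonzero ideal $\fa$ of $\Lambda$ contains $tT$ for some $t \in K^\times$.
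\end{lemma}

\begin{proof}
For $a \in \Lambda$, let $\chi_a$ be the characteristic polynomial of left multiplication by $a$ on $M_r(K)$, so that $\chi_a(a) = 0$. Let $T$ be generated by the coefficients of $\chi_a$, where $a$ runs through the words of length at most $2r$ in a finite set of generators of $\Lambda$. Since $M_r(K)$ satisfies the standard identity of degree $2r$, Shirshov's theorem shows that $T\Lambda$ is a finitely generated $T$-module.

Let $G \subseteq \fa \cap K$ be the $k$-span of the values of $g$ on $\fa$. As $K\fa = M_r(K)$ and $g$ is multilinear, $G \neq 0$. Since $g$ is alternating in $r^2 = \dim_K M_r(K)$ variables,
$$
g\big((\lambda - a)x_1, \ldots, (\lambda - a)x_{r^2}, y\big) = \chi_a(\lambda)\, g(x_1, \ldots, x_{r^2}, y)
$$
for all $\lambda \in K$. Comparing the coefficients of the powers of $\lambda$ shows that $G$ is stable under multiplication by the coefficients of $\chi_a$. Hence $TG \subseteq G \subseteq \fa$, and any $0 \neq t \in G$ will do.
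\end{proof}

\end{document}
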